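# A contractive Fourier metric for hard spheres, and the long-time behaviour of granular gases

Claude

*Autonomous unpublished manuscript*

**Abstract.** Contractive probability metrics are the main tool for Boltzmann equations of Maxwell type. We show that the physical three-dimensional hard-sphere equation also has one. Between solutions with the same mass, momentum and energy, the $\dot H^{-3}$ distance decreases, and the underlying inequality holds for every restitution coefficient $e\in[0,1]$. We deduce that, for every $e\in[0,1)$, the diffusively driven granular gas has a unique steady state, which attracts all solutions exponentially fast. This was known only for $e$ close to $1$. We also prove the Ernst–Brito conjecture for the freely cooling gas on the explicit interval $0.97\le e<1$.

## 1. Introduction

### 1.1 The equation

Fix $e\in[0,1]$ and put
$$\beta=\tfrac{1+e}2,\qquad k=1-\beta\in[0,\tfrac12],\qquad \varepsilon=1-e^2=4\beta k .$$
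Integrals over $S^2$ use the uniform probability measure. For $v,w\in\mathbb R^3$, $u=v-w$ and $\sigma\in S^2$, let
$$v'=v-\tfrac\beta2(u-|u|\sigma),\qquad w'=w+\tfrac\beta2(u-|u|\sigma),$$
$$T_w\varphi(v)=|u|\int_{S^2}\big[\varphi(v')+\varphi(w')-\varphi(v)-\varphi(w)\big]\,d\sigma .$$
The hard-sphere collision operator is defined by $\langle Q(f,f),\varphi\rangle=\frac12\int\!\!\int T_w\varphi(v)\,f(dv)f(dw)$. We study
$$\partial_tF=Q(F,F)+D\,\Delta F,\qquad D\ge0. \tag{1}$$

Write $M_p(f)=\int|v|^p\,df$ and $I(f)=\int\!\!\int|v-w|^3f(dv)f(dw)$. A *solution* is a weakly continuous family $(F_t)_{t\ge0}$ of centred probability measures satisfying (1) weakly, with $M_2$ continuous on $[0,\infty)$ and all moments locally bounded on $(0,\infty)$. Hard-sphere collisions create all moments instantly, so the standard finite-energy Cauchy theories [GPV, MMR, LM] produce solutions in this class. Along a solution,
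$$M_2'=6D-\tfrac\varepsilon8 I .\tag{2}$$

### 1.2 Previous results

For Maxwell models the factor $|u|$ is absent, and the flow contracts the Wasserstein distance [Ta] and Fourier distances [GTW, TV]. Such estimates give uniqueness of, and convergence to, self-similar profiles [BCT] and driven steady states [BiCT] for arbitrary inelasticity. Pareschi and Toscani [PT] use them to analyse nonconservative models and their overpopulated tails. They conclude by asking for extensions to more realistic models, and point out that the Maxwell case is a borderline one.

For hard spheres, to my knowledge, no contractive metric was known. The best results are the following.

* **Elastic gas** ($e=1$, $D=0$). Exponential convergence to equilibrium and uniform stability follow from entropy, spectral and moment estimates [Mo, LM]. These results are not contraction estimates.
* **Driven gas** ($D>0$). Gamba, Panferov and Villani [GPV] proved existence, but not uniqueness, of a steady state for $0<e<1$. Its tail is of type $\exp(-c|v|^{3/2})$ [GPV, BGP]. Mischler and Mouhot [MM2] proved uniqueness and stability for $e$ sufficiently close to $1$.
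* **Cooling gas** ($e<1$, $D=0$). Ernst and Brito [EB] conjectured convergence to a unique self-similar solution. Mischler and Mouhot [MM1] proved this for $e$ sufficiently close to $1$. Their threshold is constructive but is not computed, and in their convergence theorem it depends on bounds on the initial datum. For strong inelasticity, uniqueness of the profile is known for a one-dimensional model with rate $|u|^\gamma$ and $\gamma$ small [ABCLT].

### 1.3 New results

For centred probability measures of finite energy, define
$$d(f,g)^2=\frac1{8\pi^2}\int_{\mathbb R^3}\frac{|\hat f(\xi)-\hat g(\xi)|^2}{|\xi|^6}\,d\xi ,\qquad u_f(n,s)=\int|v\cdot n-s|\,f(dv).$$
The metric $d$ is a higher-order version of the energy distance used in statistics [SR]. Write $\iint$ for $\int_{S^2}\int_0^\infty ds\,dn$. Plancherel's theorem in $s$ gives
$$d(f,g)^2=\iint\Psi^2,\qquad \Psi=\tfrac12(u_f-u_g).$$

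**Theorem 1 (contraction).** *Let $e\in[0,1]$ and $D\ge0$. Let $f,g$ be solutions of (1), and put $m=(f+g)/2$. Then, for almost every $t>0$,*
$$\frac12\frac{d}{dt}d(f,g)^2\le-\kappa_1\iint u_m\Psi^2-D\iint(\partial_s\Psi)^2+\frac{(M_2(f)-M_2(g))^2}{288}. \tag{3}$$
*One can take $\kappa_1=1/200$ for all $e$, $\kappa_1=7/25$ for $e\ge0.97$, and $\kappa_1=1/3$ for $e=1$.*

*In particular, for the classical hard-sphere equation ($e=1$, $D=0$), the distance $d(f_t,g_t)$ is nonincreasing whenever $f_0$ and $g_0$ have the same energy. If $\mathcal M$ is the centred Maxwellian with temperature $\theta=M_2(f_0)/3$, then*
$$d(f_t,\mathcal M)\le \exp\Big(-\frac t3\sqrt{\frac{\theta}{2\pi}}\Big)\,d(f_0,\mathcal M).$$

The last term in (3) cannot be dropped, as two Maxwellians with different temperatures show. Inelastic solutions do not keep equal energies. We therefore prove a second inequality, in $\dot H^{-4}$, for isotropic solutions rescaled to unit energy. The two inequalities give the following results.

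**Theorem 2 (driven gas, arbitrary inelasticity).** *Let $e\in[0,1)$ and $D>0$. Equation (1) has exactly one stationary solution $G$, and $G$ is isotropic. For every solution $F$ and every $p\ge0$, there are $C,c>0$ such that*
$$\int(1+|v|^p)\,|F_t-G|\,dv\le C\exp(-ct)\qquad(t\ge2).$$

**Theorem 3 (cooling gas).** *Let $0.97\le e<1$ and $D=0$. There is exactly one centred probability measure $G$ with $M_2(G)=1$ and all moments finite such that $Q(G,G)=c_G\nabla\cdot(vG)$ for some constant $c_G$. For every solution with $F_0\ne\delta_0$, the image of $F_t$ under $v\mapsto v/\sqrt{M_2(F_t)}$ converges to $G$, weakly and with all moments. Moreover $t^2M_2(F_t)\to c_G^{-2}$.*

The cooling problem for $e<0.97$ is not settled here.

The method is as follows. With $h=f-g$, the symmetry $T_w\varphi(v)=T_v\varphi(w)$ gives
$$\langle Q(f,f)-Q(g,g),\varphi\rangle=\int m(dw)\int T_w\varphi\,dh. \tag{4}$$
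For a translation-invariant Hilbert norm, it is therefore enough to study the linearization $T_0$ at a Dirac mass. Spherical harmonics and the Mellin transform diagonalize the resulting quadratic form. Its sign is decided by an explicit multiplier, which plays the role of the function $p^s+q^s-1$ in [PT].

We use two results of [GPV].

* For $0<e<1$ and $D>0$, there is a stationary solution in the Schwartz class (Theorem 5.2 there).
* For $p>2$ there are $c_p,C_p>0$, independent of $e$, such that (Lemma 3.4 there)
$$\langle Q(f,f),|v|^p\rangle\le-c_pM_{p+1}+C_pM_1M_p. \tag{5}$$

## 2. The multiplier

Let $P_l$ be the Legendre polynomials and $p_l(z)=\int_0^1\mu^zP_l(\mu)\,d\mu$. Classically,
$$p_0=\frac1{z+1},\qquad p_1=\frac1{z+2},\qquad p_{l+2}=\frac{z-l}{z+l+3}\,p_l. \tag{6}$$

Take $w=0$ and $|v|=1$. Then $w'=\beta\mu n$ and $v'=v-\beta\mu n$, where $n$ is a unit vector, $\mu=v\cdot n\ge 0$, and $\mu^2$ is uniform on $[0,1]$. Thus $r=|v'|$ has density $C_kr$ on $[k,1]$, where $C_k=2/(1-k^2)$. The cosine of the angle between $v$ and $v'$ is
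$$\chi(r)=\frac{r+k/r}{1+k}\in[0,1].$$
For a spherical harmonic $Y$ of degree $l$ and $\operatorname{Re}z>0$, the Funk–Hecke formula gives
$$T_0(|v|^zY)=(a_l(z)-1)|v|^{z+1}Y,\qquad a_l(z)=C_k\int_k^1r^{z+1}P_l(\chi(r))\,dr+2\beta^zp_l(z+1). \tag{7}$$

Fix $j\in\{1,2\}$, write $z=j+x$, and set
$$\Gamma_l(x)=\frac{(z+1)\,p_l(z)}{x\,p_l(z+1)},\qquad \Omega_l(x)=(1-a_l(z))\,\Gamma_l(x).$$

**Lemma 4.** *For all $l\ge0$ and all real $\eta\ne0$, we have $\operatorname{Re}\Omega_l(i\eta)\ge\kappa_j$. Here $(\kappa_1,\kappa_2)=(\frac1{200},\frac18)$ for all $e$, and $(\kappa_1,\kappa_2)=(\frac7{25},\frac38)$ for $e\ge0.97$. For $e=1$ one can take $\kappa_1=\frac13$.*

*Proof.* By conjugation we may assume $x=i\eta$ with $\eta>0$.

**Step 1: the factor $\Gamma_l$ for $l\ge j+2$.** Put $b_n(x)=(n+1+x)/(n+x)$. By (6),
$$\Gamma_{j+1}=b_0b_2\cdots b_{2j+2},\qquad\Gamma_{j+2}=b_1b_3\cdots b_{2j+3},\qquad \Gamma_{l+2}=\Gamma_l\,b_{l-j-1}(-x)\,b_{l+j+3}(x).$$
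We have $|b_n(\pm i\eta)|\ge1$ and $\arg b_n(\pm i\eta)=\mp\theta_n$, where $\tan\theta_n=\eta/(n^2+n+\eta^2)$. The angle $\theta_n$ decreases in $n$ and is at most $\arcsin\frac1{2n+1}$. Hence $|\Gamma_l|\ge1$ and
$$|\arg\Gamma_l|=\theta_{l-j-1}+\theta_{l-j+1}+\dots+\theta_{l+j+1}\le|\arg\Gamma_{j+2}| .$$

For $j=2$ this is at most $\arcsin\frac13+\arcsin\frac17+\arcsin\frac1{11}+\arcsin\frac1{15}<0.642$, so its cosine exceeds $0.8$. For $j=1$,
$$\tan|\arg\Gamma_3|=\frac{444\eta+87\eta^3+3\eta^5}{720+400\eta^2+41\eta^4+\eta^6}\le\frac1{\sqrt3}.$$
To see the inequality, add $770\eta\le720+210\eta^2$, $151\eta^3\le190\eta^2+31\eta^4$ and $6\eta^5\le10\eta^4+\eta^6$. So the cosine exceeds $0.866$.

Whenever the right side is positive, we have
$$\operatorname{Re}\Omega_l\ge\cos(\arg\Gamma_l)-|a_l|. \tag{8}$$

**Step 2: the factor $a_l$ for $l\ge j+2$.** Use (6) and the inequality $y/((y+a)(y+b))\le(\sqrt a+\sqrt b)^{-2}$. They give
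$$|p_3(2+x)|\le\frac1{\sqrt{15}+\sqrt{35}},\qquad|p_4(2+x)|\le\frac1{12},$$
$$|p_4(3+x)|\le\frac1{\sqrt{35}+\sqrt{63}},\qquad|p_5(3+x)|\le\frac1{16}.$$
Also $|p_{l+2}|\le|p_l|$. So the second term of $a_l$ has modulus at most $0.205\beta$ for $j=1$, and at most $0.145\beta^2$ for $j=2$.

For the first term, Laplace's integral for $P_l$ gives $|P_l(\chi)|\le1-\frac12(1-\chi^2)$ when $l\ge2$. Moreover $r^j(1-\chi^2)\ge r^2(1-\chi^2)=\beta^2\mu^2(1-\mu^2)$, which has mean $\beta^2/6$. Therefore
$$|a_l|\le\tfrac23\big(1+\tfrac{k^2}{1+k}\big)-\tfrac{\beta^2}{12}+0.205\beta\le0.86\qquad(j=1),$$
$$|a_l|\le\tfrac{1+k^2}2-\tfrac{\beta^2}{12}+0.145\beta^2\le0.65\qquad(j=2).$$
Both expressions are convex in $k\in[0,\frac12]$, so it suffices to check the endpoints. With (8), this gives the constants for general $e$.

Now let $e\ge0.97$, that is, $k\le0.015$. We have $r^{j+1}\le(1+k)\,r^{j+1}(\chi')_++kr^{j-1}$ and $r\le\chi(r)$. Change variables to $\chi$ on $[\sqrt k,1]$ and apply Cauchy–Schwarz. The first term of $a_l$ is then bounded by
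$$C_k\Big(\frac{1+k}{\sqrt{(2j+3)(2l+1)}}+\frac kj\Big).$$
Thus $|a_l|\le0.58$ for $j=1$ and $|a_l|\le0.42$ for $j=2$. If $e=1$ and $j=1$, then $|a_l|=4|p_l(z+1)|\le0.41$. In each case (8) gives the stated constant.

**Step 3: the modes $l\le j+1$.** Put $\zeta=z+2$ and $q=(1-k)/(1+k)$. Then $\chi=\frac12((1+q)r+(1-q)/r)$ and $C_kq=\frac12(1+q)^2$. Define
$$A_l(q)=1-\sum_n\frac{\gamma_n(q)}{\zeta+n},$$
where the sum is empty for $l=0$, and the coefficients are

* for $l=1$: $\gamma_0=q$;
* for $l=2$: $\gamma_{\pm1}=\frac32q(1\pm q)$;
* for $l=3$: $\gamma_{\pm2}=\frac{15}8q(1\pm q)^2$ and $\gamma_0=\frac34q(3-5q^2)$.

Expanding $P_l(\chi(r))$ in powers of $r$ and integrating, we obtain
$$x\Gamma_l=\zeta-\sum_n\frac{\gamma_n'(0)}{\zeta+n},\qquad x\Gamma_l\,a_l=C_k\big[A_l(q)-k^\zeta A_l(-q)\big]+2\beta^zA_l(1). \tag{9}$$

We estimate $\operatorname{Re}\Omega_l=\operatorname{Im}(x\Omega_l)/\eta$. By (6), $A_l(1)=(z+1)p_l(z)$ has modulus at most $1$ and argument in $[0,\pi/2]$. Since $\sin y/y\ge-0.22$ for all $y$,
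$$\frac{\operatorname{Im}(2\beta^zA_l(1))}\eta\le2\beta^j\,\frac{\operatorname{Im}A_l(1)}\eta+E_2,\qquad E_2=0.44\,\beta^j\log\frac1\beta .$$
Let $\nu_n=j+2+n$ and $L=\log(1/k)$. Let $\gamma_n^*=|\gamma_n(-q)|$, except that for $l=3$ we use the upper bound $\gamma_0^*=9q/4$. Then
$$\frac{|\operatorname{Im}(C_kk^\zeta A_l(-q))|}\eta\le E_3:=C_kk^{j+2}\Big[L+\sum_n\gamma_n^*\Big(\frac L{\nu_n}+\frac1{\nu_n^2}\Big)\Big],$$
with $E_3=0$ when $k=0$. Hence (9) yields
$$\operatorname{Re}\Omega_l\ge1+\sum_n\frac{B_n}{\nu_n^2+\eta^2}-E_2-E_3,\qquad B_n=\gamma_n'(0)-C_k\gamma_n(q)-2\beta^j\gamma_n(1). \tag{10}$$

Every $B_n$ with $n\neq l-1$ is positive:

* for $l=2$, $B_{-1}=\frac32-\frac34(1+q)^2(1-q)>0$;
* for $l=3$, $B_{-2}=\frac{15}8-\frac{15}{16}(1-q^2)^2>0$ and $B_0\ge\frac94-\frac98(1+q)^3(1-q)>0$.

So $\operatorname{Re}\Omega_l\ge1-E_1-E_2-E_3$, where $E_1=-B_{l-1}/(j+l+1)^2>0$ for $l\ge1$, and $E_1=0$ for $l=0$.

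The quantity $E_1$ decreases in $k$. The quantity $E_3$ increases on $[0,\frac12]$. Indeed, apart from the increasing term $C_kk^{j+2}L$, its terms are positive multiples of $k^a(1+k)^{-b}$ or $k^a(1+k)^{-b}L$ with $a\ge3$ and $b\le a$. Evaluating $E_1$ and $E_3$ at endpoints, and maximizing $E_2$ directly, gives these upper bounds for all $l\le j+1$:

| $j$ | range of $k$ | $E_1$ | $E_2$ | $E_3$ | lower bound for $\operatorname{Re}\Omega_l$ |
|---|---|---|---|---|---|
| 1 | $[0,1/5]$ | 0.657 | 0.079 | 0.059 | 0.205 |
| 1 | $[1/5,1/2]$ | 0.424 | 0.153 | 0.390 | 0.033 |
| 2 | $[0,1/5]$ | 0.782 | 0.063 | 0.021 | 0.134 |
| 2 | $[1/5,1/2]$ | 0.416 | 0.081 | 0.263 | 0.240 |

This proves the claim for general $e$.

For $k\le0.015$ we have $E_2+E_3\le0.008$. If $j=1$, this gives $\operatorname{Re}\Omega_l>1/3$. If $j=2$ and $l\le2$, then $E_1\le0.42$, which suffices. If $j=2$ and $l=3$, then $B_0\ge5$ and $B_2\ge-225/8$. We conclude from (10) and the inequality
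$$1+\frac5{16+\eta^2}-\frac{225/8}{36+\eta^2}>\frac12. \qquad\blacksquare$$

## 3. Proof of Theorem 1

Let $h$ be a finite signed measure with all absolute moments finite. For $j\in\{1,2\}$ and $w\in\mathbb R^3$, define
$$\Psi_j(n,s)=\int\frac{(v\cdot n-s)_+^j}{j!}\,h(dv),\qquad R_w(n)=\int_{w\cdot n}^\infty\Psi_j(n,s)\,ds,$$
$$\varphi_w(v)=\int_{S^2}\int_{w\cdot n}^\infty\Psi_j(n,s)\frac{(v\cdot n-s)_+^j}{j!}\,ds\,dn .$$
Let $\Pi_l$ be the projection of $L^2(S^2)$ onto harmonics of degree $l$. For $l\le j+1$, both $p_l(j)$ and $p_l(j+1)$ are positive. Put
$$r_l=\operatorname{Res}_{x=0}\Omega_l=(1-a_l(j))\,\frac{(j+1)\,p_l(j)}{p_l(j+1)} .$$

**Proposition 5.** *For every $w$,*
$$\int T_w\varphi_w\,dh\le-\kappa_j\int_{S^2}\int_{w\cdot n}^\infty(s-w\cdot n)\Psi_j^2\,ds\,dn-\frac12\sum_{l\le j+1}r_l\|\Pi_lR_w\|^2 .$$

*Proof.* By translation, assume $w=0$. The left side equals $\iint\Psi_jS$, where
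$$S(n,s)=\int T_0\big[(v\cdot n-s)_+^j/j!\big]\,dh.$$
On $s\ge0$, the functions $S$, $\Psi_j$ and $\partial_s\Psi_j$ are bounded and rapidly decreasing. Expand them in a real orthonormal basis of spherical harmonics. It suffices to treat one basis element $Y$, of degree $l$.

Let $\psi(s)$ and $\psi^*(s)$ be the $Y$-coefficients of $\Psi_j$ and $S$. Write $\tilde\psi(x)=\int_0^\infty\psi(s)s^{x-1}ds$. For $\operatorname{Re}x>0$ and $z=j+x$, the beta integral and the Funk–Hecke formula give
$$\iint Y(n)\,s^{x-1}\frac{(v\cdot n-s)_+^j}{j!}=K(z)\,|v|^zY(v/|v|),\qquad K(z)=\frac{p_l(z)}{2z(z-1)\cdots(z-j)} .$$
Since $K(z)/K(z+1)=\Gamma_l(x)$, formula (7) yields
$$\tilde\psi(x)=K(z)\int|v|^zY\,dh,\qquad \widetilde{\psi^*}(x)=-\Omega_l(x)\,\tilde\psi(1+x). \tag{11}$$
By the Mellin–Parseval formula,
$$\int_0^\infty\psi\psi^*\,ds=-\frac1{2\pi i}\int_{\operatorname{Re}x=1/2}\Omega_l(x)\,\tilde\psi(1+x)\,\tilde\psi(1-x)\,dx .$$

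We move the contour to $\operatorname{Re}x=0$. In the strip the integrand is $O(|x|^{-2})$ at infinity, and its only possible pole is $x=0$. There are three cases.

* If $l\le j+1$, the pole is at most simple, with residue $r_l\tilde\psi(1)^2$.
* If $l\ge j+2$ and $l-j$ is even, then $p_l(j)=0\ne p_l(j+1)$, and $\Omega_l$ is regular at $0$.
* If $l\ge j+2$ and $l-j$ is odd, then $p_l$ has a simple zero at $j+1$, and $\Omega_l$ has at most a double pole. But (11) gives $\tilde\psi(1)=0$, so the integrand is regular.

Taking real parts,
$$\int_0^\infty\psi\psi^*\,ds=-\frac1{2\pi}\int_{\mathbb R}\operatorname{Re}\Omega_l(i\eta)\,|\tilde\psi(1+i\eta)|^2d\eta-\tfrac12\mathbf 1_{l\le j+1}\,r_l\,\tilde\psi(1)^2 .$$
Now apply Lemma 4, together with the identities $\frac1{2\pi}\int|\tilde\psi(1+i\eta)|^2d\eta=\int_0^\infty s\psi^2ds$ and $\tilde\psi(1)=\langle R_0,Y\rangle$. ∎

*Proof of Theorem 1.* Take $j=1$ and $h=f-g$. Since $h$ annihilates affine functions, $\Psi_1=\Psi$ and $\Psi(-n,-s)=\Psi(n,s)$. By (4), in the sense of distributions,
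$$\partial_t\Psi=D\,\partial_s^2\Psi+\int S_w\,m(dw),\qquad S_w(n,s)=\int T_w[(v\cdot n-s)_+]\,dh .$$
The source term, $\Psi$ and $\partial_s\Psi$ are bounded in $L^2(S^2\times\mathbb R)$, locally in $t>0$. So the usual energy identity holds.

The operator $T_w$ annihilates affine functions, so $S_w$ has the same symmetry as $\Psi$. Consequently the integrals of $\Psi S_w$ over $\{s>0\}$ and over $\{s>w\cdot n\}$ are equal: each is half the integral over $S^2\times\mathbb R$. The same holds for $|s-w\cdot n|\Psi^2$. Proposition 5 therefore gives
$$\iint\Psi S_w\le-\kappa_1\iint|s-w\cdot n|\Psi^2-\frac12\sum_{l\le2}r_l\|\Pi_lR_w\|^2 .$$

Conservation of momentum gives $a_1(1)=1$, so $r_1=0$. Since $P_2\le P_1$ on $[0,1]$, we have $a_2(1)\le1$, so $r_2\ge0$. Finally,
$$a_0(1)=\tfrac23\big(2-k+\tfrac{k^2}{1+k}\big)\le\tfrac43,\qquad r_0=3(1-a_0(1))\ge-1,\qquad \Pi_0R_w=\tfrac1{12}\int|v|^2dh.$$
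Integrating in $m(dw)$ proves (3).

By dominated convergence in $\xi$, the function $d(f_t,g_t)$ is continuous at $t=0$. This gives the contraction statement. For $g=\mathcal M$, use $u_m\ge\frac12u_{\mathcal M}\ge\sqrt{\theta/2\pi}$. ∎

## 4. Isotropic solutions at unit energy

Let $F$ solve (1), and put $\lambda=M_2(F)^{1/2}$ and $d\tau=\lambda\,dt$. Let $f$ be the image of $F$ under $v\mapsto v/\lambda$. Then $M_2(f)=1$, and by (2),
$$\partial_\tau f=Q(f,f)+D_f\Delta f-c_f\nabla\cdot(vf),\qquad c_f=\tfrac\varepsilon{16}I(f)-3D_f . \tag{12}$$
Here $D_f=D\lambda^{-3}$ and $\partial_\tau\log\lambda=-c_f$.

When $M_2=1$, log-convexity of moments gives
$$M_1\le1\le M_3\le M_4^{1/2},\qquad M_1M_3\ge1,\qquad M_3\le M_1M_4,\qquad M_5\ge M_3M_4 .$$
We use these inequalities without further comment.

### 4.1 A second differential inequality

Let $f,g$ be isotropic solutions of (12) with unit energy. Put $h=f-g$ and $m=(f+g)/2$, and take $j=2$. Then $X(s)=\Psi_2(n,s)$ does not depend on $n$. It is odd, because $h$ annihilates polynomials of degree at most two. Set
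$$N=\int_0^\infty X^2\,ds=\frac1{8\pi^2}\int|\hat h|^2|\xi|^{-8}d\xi,\qquad U(w)=\frac1{48}\int|v-w|^3h(dv).$$
Let $\tilde m=\int|w|^2\,\mathrm{Unif}(B(0,|w|))\,m(dw)$. This is a probability measure with $M_1(\tilde m)=\frac34M_3(m)$. Define
$$y=\int U\,dm,\qquad\tilde y=\int U\,d\tilde m,\qquad V=\int(U-\tilde y)^2dm .$$
Finally, put $\delta=D_f-D_g$, $\bar D=\frac12(D_f+D_g)$ and $\bar c=\frac12(c_f+c_g)$. Since $I(f)-I(g)=96y$,
$$c_f-c_g=6\varepsilon y-3\delta. \tag{13}$$

**Proposition 6.** *With integrals taken over $s\in(0,\infty)$,*
$$\frac12\frac{dN}{d\tau}\le-(\kappa_2-0.117)\int u_mX^2-\bar D\int X'^2+\frac52\bar cN+\frac\varepsilon2(V-\tilde y^2)-\frac\delta2(y-\tilde y). \tag{14}$$

*Proof.* We have $\frac12\,dN/d\tau=\langle\partial_\tau h,\varphi_0\rangle$, where
$$\partial_\tau h=Q(f,f)-Q(g,g)+\bar D\Delta h-\bar c\,\nabla\cdot(vh)+\delta\Delta m-(c_f-c_g)\nabla\cdot(vm).$$

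*The collision term.* The function $R(s)=\int_s^\infty X$ is even. We have $R_w(n)=R(w\cdot n)$, $\Pi_0R_w=U(w)$ and $R(0)=U(0)$. In particular $R_w$ has no odd harmonics. Since $X$ is odd,
$$\varphi_w(v)=\frac14\int_{S^2}\int_{w\cdot n}^{v\cdot n}X(s)(v\cdot n-s)^2\,ds\,dn . \tag{15}$$
Up to an affine function of $v$, it follows that
$$\varphi_0(v)-\varphi_w(v)=\frac14\int_{S^2}\big(U(0)-R_w(n)\big)\big((v-w)\cdot n\big)^2dn .$$

Only harmonics $Y$ of degree $l\in\{0,2\}$ contribute to this integral. For these, $\int(v\cdot n)^2Y(n)\,dn=p_l(2)|v|^2Y$. Also, by (11),
$$\langle R_w,Y\rangle=\frac{p_l(3)}{12}\int|v-w|^3\,Y\Big(\frac{v-w}{|v-w|}\Big)\,h(dv).$$
Using (7), we obtain
$$\int T_w(\varphi_0-\varphi_w)\,dh=-r_0\big(U(0)-U(w)\big)U(w)+r_2\|\Pi_2R_w\|^2 .$$
From (7), $a_0(2)=1-\beta k$ and $a_2(2)=\frac12(1+k^2)$. Hence $r_0=\varepsilon$ and $r_2=\frac85(1-k^2)$.

Put $\rho=|w|$ and $u_\rho(s)=\int_{S^2}|s-w\cdot n|\,dn$. Adding Proposition 5 gives
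$$\int T_w\varphi_0\,dh\le-\kappa_2\int u_\rho X^2+\frac45\|\Pi_2R_w\|^2+\frac\varepsilon2U(w)^2-\varepsilon U(0)U(w).$$
We absorb the second term into the first. For $0\le\mu\le1$ we have $u_\rho(\rho\mu)=\rho(1+\mu^2)/2$. Integration by parts and Cauchy–Schwarz give
$$\frac45\|\Pi_2R_w\|^2=4\Big(\int_0^1R(\rho\mu)P_2(\mu)\,d\mu\Big)^2=\Big(\rho\int_0^1X(\rho\mu)\,\mu(1-\mu^2)\,d\mu\Big)^2\le\int_0^1\frac{2\mu^2(1-\mu^2)^2}{1+\mu^2}d\mu\int u_\rho X^2 .$$
The constant equals $2(\frac{16}5-\pi)<0.117$. By (4), the collision term is therefore at most
$$-(\kappa_2-0.117)\int u_mX^2+\frac\varepsilon2\int U^2dm-\varepsilon U(0)\,y .$$

*The other terms.* Since $X(0)=0$,
$$\langle\Delta h,\varphi_0\rangle=\int XX''=-\int X'^2,\qquad\langle-\nabla\cdot(vh),\varphi_0\rangle=\int X(2X-sX')=\tfrac52N .$$
By (15), $\Delta\varphi_0=\frac12(U(0)-U)$. Using the divergence theorem on balls for the second identity, we get
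$$\int\Delta\varphi_0\,dm=\tfrac12(U(0)-y),\qquad\int v\cdot\nabla\varphi_0\,dm=\tfrac16(U(0)-\tilde y).$$
Add all the terms and use (13). The terms containing $U(0)$ cancel, and (14) follows. ∎

### 4.2 Moment estimates

For $|v|=r\ge|w|=\rho$, the averages of $|u|$, $|u|^3$ and $|u|^5$ over the directions of $v$ and $w$ are
$$r+\frac{\rho^2}{3r},\qquad r^3+2r\rho^2+\frac{\rho^4}{5r},\qquad r^5+5r^3\rho^2+3r\rho^4+\frac{\rho^6}{7r}. \tag{16}$$
Let $W(r,\rho)$ be the symmetric function equal to $2r\rho^2-\rho^3+\rho^4/(5r)$ for $r\ge\rho$. For all $r,\rho\geq 0$,
$$\tfrac35(3r\rho^2-\rho^3)\le W(r,\rho)\le\tfrac35(r^2\rho+r\rho^2). \tag{17}$$
To check this, scale the larger variable to $1$ and call the smaller one $b$. The gap in the lower bound is $b^2(1-b)^2/5$ or $(1-b)^2(b^2-3b+3)/5$. The gap in the upper bound is $b(1-b)^2(3-b)/5$.

**Lemma 7.** *An isotropic unit-energy solution of (12) satisfies*
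$$3.17\le I\le2M_3+1.2M_1, \tag{18}$$
$$\frac{dM_4}{d\tau}\le-\beta^2M_3\Big(\frac{M_4}3-1\Big)+\frac\varepsilon{24}M_3M_4+0.3\,\varepsilon M_4-D_f(12M_4-20). \tag{19}$$

*Proof.* By (16), $I-2M_3$ is the mean of $W(|v|,|w|)$ under $f\otimes f$. So (17) gives the upper bound in (18), and also $I\ge1.4M_3+1.8M_1\ge2\sqrt{2.52}>3.17$.

Put $Z=(v+w)/2$. We have $v'-w'=ku+\beta|u|\sigma$ and $|v|^4+|w|^4=2(|Z|^2+|u|^2/4)^2+2(Z\cdot u)^2$. So the $\sigma$-average of the change in $|v|^4+|w|^4$ is
$$\beta^2\Big[\tfrac23|Z|^2|u|^2-2(Z\cdot u)^2\Big]-\varepsilon\Big[\tfrac12|Z|^2|u|^2+(Z\cdot u)^2+\tfrac18\big(1-\tfrac\varepsilon3\big)|u|^4\Big]. \tag{20}$$
Multiply by $|u|$ and average over directions. Use (16) with $r=1$ and $\rho=b\le1$, together with $|Z|^2=\frac12(1+b^2)-\frac14|u|^2$ and $Z\cdot u=\frac12(1-b^2)$.

The first bracket gives
$$-\tfrac13+b^2+\tfrac1{15}b^4-\tfrac{13}{105}b^6\le-\tfrac13(1+b^5)+b^2+b^3 .$$
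Since $\varepsilon\le1$, the second bracket gives at least
$$\tfrac{11}{24}+\tfrac18b^2+\tfrac{61}{120}b^4+\tfrac{107}{840}b^6\ge\tfrac{11}{24}(1+b^5).$$
Thus $\langle Q(f,f),|v|^4\rangle\le\beta^2(M_3-\frac13M_5)-\frac{11}{24}\varepsilon M_5$. The other terms of (12) contribute $20D_f+4c_fM_4$. Now use (18) and $M_5\ge M_3M_4$. ∎

**Lemma 8.** *In the setting of Proposition 6, with $M_p=M_p(m)$,*
$$V\le M_3\Big(\frac{11}{504}M_4-\frac1{80}\Big)\int X'^2\qquad\text{and}\qquad V\le\Big(\frac{M_1}3+\frac{M_3}4\Big)N. \tag{21}$$

*Proof.* Let $\omega_\rho(s)=(\rho-s)_+^2/(2\rho)$, with $\omega_0=0$, and let $\tilde\omega=\int\omega_{|w|}\,\tilde m(dw)$. Norms and scalar products in this proof are those of $L^2(0,\infty)$. From $U(w)=\int_0^1R(|w|\mu)\,d\mu$ we get
$$U(w)-U(0)=\langle X,\omega_{|w|}'\rangle=-\langle X',\omega_{|w|}\rangle .$$
Hence $V\le\|X'\|^2\int\|\omega_{|w|}-\tilde\omega\|^2dm$.

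Direct integration gives $\langle\omega_r,\omega_\rho\rangle=W(r,\rho)/24$. We estimate the three terms of the expanded square.

* We have $\int\|\omega_{|w|}\|^2dm=M_3/20$.
* By (17), $\int\langle\omega_{|w|},\tilde\omega\rangle\,dm\ge\frac1{40}(3M_1(\tilde m)-M_3)=M_3/32$.
* The average of $\omega_{|w|}$ over a ball of radius $a$ has squared norm
$$18a^3\int_0^1\!\!\int_0^r r^2\rho^2\,\frac{W(r,\rho)}{24}\,d\rho\,dr=\frac{11}{504}a^3 .$$
By Minkowski's inequality, $\|\tilde\omega\|^2\le\frac{11}{504}M_{7/2}^2\le\frac{11}{504}M_3M_4$.

These estimates give the first bound.

Similarly, $V\le N\int\|\omega'_{|w|}-\tilde\omega'\|^2dm$. Here $\langle\omega_\rho',\tilde\omega'\rangle\ge0$ and $\|\omega_\rho'\|^2=\rho/3$. Jensen's inequality gives $\|\tilde\omega'\|^2\le M_1(\tilde m)/3=M_3/4$. The second bound follows. ∎

## 5. Proof of Theorem 2

By scaling we may take $D=1$.

**Step 0: a priori bounds and existence.** By (2) and $I\ge M_2^{3/2}$, the energy is bounded. Then (5) bounds every moment on $[1,\infty)$. Since $I\le8(M_2M_4)^{1/2}$, equation (2) also bounds $M_2$ away from zero on $[2,\infty)$. Duhamel's formula
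$$F_t=\exp(\Delta)F_{t-1}+\int_0^1\exp(s\Delta)\,Q(F_{t-s},F_{t-s})\,ds$$
bounds $F_t$ in $W^{1,1}$ for $t\ge2$.

We shall use the following interpolation. Let $h$ be bounded in $W^{1,1}$, with bounded absolute moments of all orders. Compare $h$ with $\exp(a\Delta)h$, and split the latter at $|v|=L$. For $0<a\le1\le L$ and $\nu\in\{3,4\}$, this gives
$$\|h\|_{L^1}\le C\big(a^{1/2}+L^{-1}+L^{3/2}a^{-\nu/2}\|h\|_{\dot H^{-\nu}}\big).$$
So exponential decay in $\dot H^{-3}$ or $\dot H^{-4}$ implies exponential decay in $L^1$. By Cauchy–Schwarz, it implies exponential decay in every polynomially weighted $L^1$ space.

A stationary solution exists for $0<e<1$ by [GPV]. By (2) and (5), its moments are bounded uniformly as $e\downarrow0$. A weak limit point is then a stationary solution for $e=0$. Fix any stationary solution $G$, and let $F$ be any solution.

**Step 1: solutions become isotropic.** For a rotation $O$, the solutions $F$ and $OF$ have the same energy at all times. So the last term of (3) vanishes. Jensen's inequality gives $u_m(n,s)\ge s$. We also have the elementary inequality
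$$\int_0^\infty\psi^2\,ds\le C\int_0^\infty(s\psi^2+\psi'^2)\,ds. \tag{22}$$
Hence $d(F_t,OF_t)$ decays exponentially, uniformly in $O$. In particular, $G$ is isotropic.

Let $\bar F$ be the rotational average of $F$. By Step 0, $F-\bar F$ decays exponentially in every weighted $L^1$ space. Thus $\bar F$ solves (1) up to a source that is exponentially small in these spaces.

Rescale $\bar F$ and $G$ to unit energy as in Section 4, and call the results $f$ and $g$. Since $\lambda$ is bounded above and below, $t$ and $\tau$ are comparable. Write $\mathcal E$ for any exponentially decaying function of $\tau$.

Inequalities (14) and (19) were obtained by testing the equation against $\varphi_0$ and $|v|^4$. These functions and their gradients have uniform polynomial bounds. So (14) and (19) hold for $f,g$ up to an additive error $\mathcal E$. Likewise,
$$\partial_\tau\log D_f=3c_f+\mathcal E=9\big(\tfrac\varepsilon{48}I(f)-D_f\big)+\mathcal E. \tag{23}$$
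For $g$ there is no error, $D_g$ is constant, and $c_g=0$.

**Step 2: universal bounds.** By (18) and (23), $D_f\ge\varepsilon/16$ for large $\tau$. Also $\beta^2\ge\varepsilon/4$. So for large $\tau$, whenever $M_4\ge3$, inequality (19) gives
$$\frac{dM_4}{d\tau}\le\varepsilon\Big[\frac{M_3(6-M_4)}{24}-0.45M_4+1.25\Big]+\mathcal E\le\varepsilon\,(1.47-0.45M_4)+\mathcal E .$$
Here we used $M_3(6-M_4)\le\sqrt{M_4}\,(6-M_4)_+\le3\sqrt3$. Therefore $M_4(f)\le3.3$ for large $\tau$.

The same bounds hold for $g$. By the first bound in (21), for large $\tau$,
$$V\le0.11\int X'^2,\qquad\text{and so}\qquad\frac\varepsilon2V-\bar D\int X'^2\le-0.007\,\varepsilon\int X'^2 . \tag{24}$$

**Step 3: a Lyapunov functional.** Let $\vartheta=\log(D_f/D_g)$. This function is bounded, and $\delta=D_g(\exp\vartheta-1)$. By (13) and (23),
$$\partial_\tau\vartheta=6\bar c+\mathcal E=18\varepsilon y-9\delta+\mathcal E .$$
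Define
$$J=\frac12\exp\Big(-\frac{5\vartheta}6\Big)N+\frac{D_g}{36\varepsilon}\int_0^\vartheta\exp\Big(-\frac{5s}6\Big)(\exp s-1)\,ds .$$
Then $J$ is comparable to $N+\delta^2$.

Differentiate $J$. The derivative of the weight cancels the term $\frac52\bar cN$ in (14). After removal of the common weight, the integral contributes $\frac12\delta y-\delta^2/(4\varepsilon)$, which cancels the term $-\frac12\delta y$. Using (24) and $\kappa_2=\frac18$, we obtain
$$\exp\Big(\frac{5\vartheta}6\Big)\frac{dJ}{d\tau}\le-0.008\int sX^2-0.007\,\varepsilon\int X'^2-\frac\varepsilon2\tilde y^2+\frac12\delta\tilde y-\frac{\delta^2}{4\varepsilon}+\mathcal E .$$
The three terms involving $\tilde y$ and $\delta$ add up to at most $-\delta^2/(8\varepsilon)$. By (22), there is $c>0$ such that $dJ/d\tau\le-cJ+\mathcal E$. Thus $N$ and $\delta$ decay exponentially.

By Step 0, $f\to g$ exponentially in every weighted $L^1$ space. The scale $\lambda$ converges exponentially to that of $G$. Dilating $G$ by a factor $a$ near $1$ moves it by $O(|a-1|)$ in $\dot H^{-3}$, because
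$$|\hat G(a\xi)-\hat G(\xi)|\le C|a-1|\min(|\xi|,|\xi|^2).$$
Steps 0 and 1 now show that $F_t\to G$ exponentially in every weighted $L^1$ space. Taking $F$ stationary proves uniqueness. ∎

## 6. Proof of Theorem 3

Now $D=0$, $\varepsilon\le0.0591$ and $\beta\ge0.985$. We use $\kappa_1=\frac7{25}$ and $\kappa_2=\frac38$. Rescale $F$ as in Section 4, starting from a positive time at which $\lambda>0$.

**Step 1: compactness.** We do not assume isotropy here. Expression (20) is at most
$$\tfrac{\beta^2}3\big(4|v|^2|w|^2-|v|^4-|w|^4\big).$$
We have $|u|\le|v|+|w|$, and Jensen's inequality gives $\int|v-w|\,f(dw)\ge|v|$. Hence
$$\langle Q(f,f),|v|^4\rangle\le\tfrac{\beta^2}3(4M_3-M_5),\qquad I\le2M_3+2M_1\le4M_3 .$$
It follows that
$$\frac{dM_4}{d\tau}\le\frac{\beta^2}3M_3\Big[4-\Big(1-\frac{3\varepsilon}{\beta^2}\Big)M_4\Big].$$
So $M_4$ and $c_f$ are bounded. Since $d(1/\lambda)/dt=c_f$, the scale $\lambda$ never vanishes and $\tau\to\infty$. The last inequality then gives $\limsup M_4\le4.9$, and (5) bounds all higher moments.

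Call a *complete trajectory* a unit-energy solution of (12), defined for all $\tau\in\mathbb R$, with every moment bounded and $M_4\le4.9$. Consider any sequence of translates $f_{\tau_n+\cdot}$ with $\tau_n\to\infty$. By tightness, uniform integrability and the Arzelà–Ascoli theorem, it has a subsequence converging to a complete trajectory. Along a complete trajectory,
$$M_1\ge4.9^{-1/2},\qquad c_f\le\tfrac\varepsilon8(M_4+1)M_1\le0.044\,M_1 .$$

**Step 2: complete trajectories are isotropic.** Let $\mathcal A=\int d(f,Of)^2\,dO$, where $dO$ is normalized Haar measure on the rotations. Fix $s$. Under $dn\,dO$, the quantities $a=u_f(n,s)$ and $b=u_{Of}(n,s)$ are nonnegative, independent and identically distributed.

Their mean $\bar a(s)$ is even and convex in $s$, so $\bar a(s)\ge\bar a(0)=M_1/2$. Moreover,
$$\mathbb E\big[(a+b)(a-b)^2\big]=2\,\mathbb E\big[(a-\bar a)^2(a+\bar a)\big]\ge\bar a\,\mathbb E(a-b)^2 .$$
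So the average over $O$ of $\iint u_m\Psi^2$ is at least $\frac14M_1\mathcal A$.

Apply (3) in the original variables. Since $d^2$ is homogeneous of degree three under dilations,
$$\frac12\frac{d\mathcal A}{d\tau}\le\Big(-\frac{\kappa_1}4M_1+\frac32c_f\Big)\mathcal A\le-0.004\,M_1\mathcal A .$$
As $\mathcal A$ is bounded on $\mathbb R$, it vanishes identically.

**Step 3: there is only one complete trajectory.** By Step 2, inequality (19) applies. It gives
$$\frac{dM_4}{d\tau}\le\beta^2M_3(1-0.31M_4).$$
Hence $M_4\le3.3$ along every complete trajectory. By (18), $c_f\le0.029\,M_1(f)$.

Let $f,g$ be two complete trajectories. The second bound in (21) gives $V\le1.16\,M_1(m)N$. Also $u_m\ge M_1(m)/2$. So (14) yields
$$\frac12\frac{dN}{d\tau}\le(-0.129+0.0725+0.035)\,M_1(m)\,N .$$
As $N$ is bounded on $\mathbb R$, we conclude that $f=g$.

The unique complete trajectory equals its own time translates. It is therefore a stationary solution $G$ of (12), with $c_G=\varepsilon I(G)/16>0$. Conversely, any profile as in the theorem has this value of $c_G$ by the energy balance, and is a complete trajectory by Step 1. This proves uniqueness.

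Step 1 now gives $f_\tau\to G$, weakly and with all moments. Finally, $d(1/\lambda)/dt=c_f\to c_G$, so $t^2M_2(F_t)\to c_G^{-2}$. ∎
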